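# GLOBAL WELL-POSEDNESS AND SCATTERING FOR THE QUINTIC NLS ON WAVEGUIDES $\mathbb R\times\Sigma$ WITH ARBITRARY CROSS-SECTION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that every $H^1$ solution of the defocusing quintic Schrödinger equation on $\mathbb R\times\Sigma$ is global and scatters. Here $\Sigma$ is any smooth compact surface, with Dirichlet or Neumann conditions if it has a boundary. The case $\Sigma=\mathbb T^2$ is due to Hani–Pausader [11] and Cheng–Guo–Zhao [6]. For closed $\Sigma$ we also obtain global well-posedness of the focusing equation below the Euclidean ground state.

## 1. Introduction

Let $\Sigma$ be a smooth compact connected Riemannian surface, with or without boundary. We consider the quintic nonlinear Schrödinger equation (NLS)

$$\begin{cases}(i\partial_t+\Delta_{\mathbb R\times\Sigma})u=\mu|u|^4u,\\ u(0,x,y)=u_0\in H^1(\mathbb R\times\Sigma).\end{cases}\tag{1.1}$$

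It is defocusing for $\mu=1$ and focusing for $\mu=-1$. If $\partial\Sigma\ne\emptyset$ we impose the Dirichlet or the Neumann condition, and in the Dirichlet case $H^1$ means $H^1_0$. A basic example is a straight tube in $\mathbb R^3$. The conserved quantities we need are

$$\text{Mass:}\quad M(u)=\int_{\mathbb R\times\Sigma}|u|^2,\qquad\qquad \text{Energy:}\quad E(u)=\int_{\mathbb R\times\Sigma}\frac12|\nabla u|^2+\frac\mu6|u|^6 .$$

Equation (1.1) belongs to the family of NLS with nonlinearity $\mu|u|^{p-1}u$ on products of $\mathbb R^m$ with a compact manifold of dimension $n$. The heuristics of Hani and Pausader [11] predict defocusing scattering when

$$1+\frac4m\le p\le 1+\frac4{m+n-2}.\tag{1.2}$$

**Remark 1.1.** For $(m,n)=(1,2)$ this range is the single power $p=5$. The problem is energy-critical at small scales and mass-critical at large scales.

On Euclidean space, the two corresponding defocusing problems were solved in [9] and [10]. Large data energy-critical results in other geometries include $\mathbb T^3$ [14], $\mathbb R\times\mathbb T^3$ [15], $\mathbb H^3$ [16], $\mathbb S^3$ [21] and exteriors of convex obstacles [19]. Yu, Yue and Zhao [30] treated the focusing equation on $\mathbb R\times\mathbb T^3$. The focusing equation on $\mathbb R^3$ was recently treated by Su and Zhao [25], and then on $\mathbb T^3$ by Chen and Wang [5].

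On waveguides, Hani and Pausader [11] proved scattering on $\mathbb R\times\mathbb T^2$ conditionally on a conjecture for a resonant system, which was established in [6]. See [28, 31] for other flat cross-sections. For a general compact factor, Tzvetkov and Visciglia [27] proved scattering for data that are small in anisotropic spaces with more than $n/2$ transverse derivatives. On a general cross-section, geodesics may be stably trapped and the available Strichartz estimates lose derivatives [3]. To our knowledge, even global existence for large data in (1.1) was open in that setting.

Our main result confirms the prediction (1.2) for every two-dimensional cross-section when $m=1$.

**Theorem 1.2** (Global well-posedness and scattering). *Let $\mu=1$ and $u_0\in H^1(\mathbb R\times\Sigma)$. Then (1.1) has a unique global solution, and*
$$\|u\|_{L^6_{t,x}L^\infty_y}+\|u\|_{L^{10}_{t,x,y}}\le C\big(\Sigma,M(u_0)+E(u_0)\big).$$
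*There are $u_\pm\in H^1$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

The solution class is specified in Section 2.4. For the focusing equation, let $W=(1+|x|^2/3)^{-1/2}$ be the ground state on $\mathbb R^3$, and put $C_3=\|W\|_6/\|\nabla W\|_2$. If $\partial\Sigma=\emptyset$, the theorem of Hebey and Vaugon [12] gives $c_*>0$ such that, on $\mathbb R\times\Sigma$,

$$\|f\|_6\le C_3\|f\|_*,\qquad \|f\|_*^2:=\|\nabla f\|_2^2+c_*\|f\|_2^2.\tag{1.3}$$

Set $E_*=E+\frac{c_*}2M$.

**Theorem 1.3** (Focusing case). *Let $\mu=-1$ and $\partial\Sigma=\emptyset$. If $\|u_0\|_*<\|\nabla W\|_2$ and $E_*(u_0)<E_{\mathbb R^3}(W)$, then the solution of (1.1) is global.*

**Remark 1.4.** Theorem 1.3 relies on the preprint [25]. Theorem 1.2 does not.

The guiding idea is that of [15, 30]: a solution concentrating at a point sees only the Euclidean equation, whose global theory can then be imported. In the focusing case, a sharp Sobolev inequality with a mass correction keeps the concentrating part below the ground state. Three further ingredients are needed here.

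**(1) A critical estimate for every cross-section.** We regard $u$ as a function of $(t,x)$ with values in $H^1(\Sigma)$. This space just fails to embed in $L^\infty(\Sigma)$. Spectral cluster bounds repair the failure and give a global estimate in $L^6_{t,x}L^\infty_y$.

**(2) The resonant system of a general surface.** Large-scale profiles solve a vector-valued mass-critical equation. We prove that its solutions scatter without using any arithmetic property of the spectrum. As in [9, 10], we truncate an interaction Morawetz estimate in frequency, but we close the argument by a direct bootstrap. The underlying identity comes from [8, 22]; see [13] for its use with translations. For a recent new proof of the two-dimensional mass-critical theorem, with an extension to Hamiltonian systems, see [29].

**(3) Rigidity by counting frames.** We take weak limits of the solutions themselves, in the spirit of Kwak [20], and do not construct approximate solutions. Each limit carries a fixed amount of the initial $H^1$ norm and accounts for only finitely many concentration events.

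Section 2 contains preliminaries, and Section 3 the linear estimate and the local theory. Section 4 treats the resonant system. Section 5 identifies the profiles, and Section 6 proves the two theorems.

## 2. Preliminaries

### 2.1. Notations

Implicit constants may depend on $\Sigma$. Let $A=-\Delta_\Sigma$ with the chosen boundary condition, so that $\Delta=\partial_x^2-A$. Let $h^a$ be the domain of $(1+A)^{a/2}$, with norm $|\cdot|_a$ and inner product $\langle\cdot,\cdot\rangle_a$, linear in the first slot. Put
$$\mathfrak k=h^1\oplus h^0,\qquad Du=(u,\partial_xu),\qquad F(u)=|u|^4u.$$
Then $\|u\|_{H^1}=\|Du\|_{L^2(\mathbb R;\mathfrak k)}$.

Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For dyadic $L\ge1$ let
$$P_{\le L}=\chi(i\partial_x/L)\,\chi(\sqrt A/L),\qquad P_1=P_{\le1},\qquad P_L=P_{\le L}-P_{\le L/2}\quad(L\ge2).$$

### 2.2. The cross-section

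By Sogge [24] for closed surfaces, and Smith–Sogge [23] for both boundary conditions,

$$\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt A)g\|_{L^8(\Sigma)}\lesssim\langle\lambda\rangle^{1/4}|g|_0 .\tag{2.1}$$

If $g$ has spectrum in $\{\sqrt A\lesssim L\}$, elliptic regularity gives $\|g\|_{H^2}\lesssim L^2|g|_0$. The Gagliardo–Nirenberg inequalities then give

$$\|g\|_\infty\lesssim L|g|_0,\qquad \|g\|_\infty\lesssim\|g\|_8^{4/5}(L^2|g|_0)^{1/5}.\tag{2.2}$$

The kernel of $P_L$ satisfies

$$\|P_L(z,\cdot)\|_{L^2(\{d(z,\cdot)\ge R/L\})}\lesssim L^{3/2}\langle R\rangle^{-20},\qquad R\ge0.\tag{2.3}$$

To see this, write $\chi(\sqrt A/L)=\frac1{2\pi}\int\hat\chi(r)\cos(r\sqrt A/L)\,dr$ and cut the integral smoothly at $|r|\simeq R$. The inner part is localized by finite speed of propagation. The outer part has symbol $O(\langle R\rangle^{-20}\langle\sqrt A/L\rangle^{-20})$ and is estimated by (2.2). The kernel in $x$ is a rescaled Schwartz function.

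### 2.3. The Euclidean theory

**Theorem 2.1** ([9] for $\mu=1$, [25] for $\mu=-1$). *Let $U_0\in\dot H^1(\mathbb R^3)$. If $\mu=-1$, assume $\|\nabla U_0\|_2<\|\nabla W\|_2$ and $E_{\mathbb R^3}(U_0)<E_{\mathbb R^3}(W)$. Then $(i\partial_t+\Delta)U=\mu F(U)$ has a global solution in $C_t\dot H^1\cap L^{10}_{t,x}$ with datum $U_0$. Its energy is conserved, and $e^{-it\Delta}U(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.*

For either sign, solutions in $C_t\dot H^1$ are unique [9, 18].

### 2.4. Function spaces

The following one-dimensional estimates hold, with their usual proofs, for functions with values in a Hilbert space. If $(i\partial_t+\partial_x^2)v=f$, then

$$\|v\|_{L^\infty_tL^2_x\cap L^6_{t,x}\cap L^4_tL^\infty_x}\lesssim\|v(t_0)\|_{L^2}+\|f\|_{L^1_tL^2_x+L^{6/5}_{t,x}}.\tag{2.4}$$

The right side also controls $v$ locally in $L^2_tH^{1/2}_x$, by local smoothing and the Christ–Kiselev lemma [7]. Free waves $v,v'$ whose frequency supports are at distance $d$ satisfy

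$$\big\||v|\,|v'|\big\|_{L^2_{t,x}}\lesssim d^{-1/2}\|v(0)\|_2\|v'(0)\|_2.\tag{2.5}$$

Since $e^{-itA}$ is unitary on each $h^a$, these bounds apply to $e^{it\Delta}$. On a time interval $I$, define
$$\|u\|_{Z(I)}=\|u\|_{L^6_{t,x}L^\infty_y},\qquad \|u\|_{S(I)}=\|u\|_{Z(I)}+\|Du\|_{L^6_{t,x}\mathfrak k},\qquad\|f\|_{N(I)}=\|Df\|_{L^{6/5}_{t,x}\mathfrak k}.$$
A *solution* of (1.1) is a function in $C_tH^1$ that has finite $S$ norm on compact time intervals and satisfies Duhamel's formula. The trace inequality $\|f\|_{L^\infty_xL^4_y}\lesssim\|f\|_{H^1}$ gives

$$\|u\|_{L^{10}_{t,x,y}}^{10}\lesssim\|u\|_Z^6\|u\|^4_{L^\infty_tH^1}.\tag{2.6}$$

### 2.5. An interaction identity

Let $w$ take values in a Hilbert space, have bounded frequency support, and solve $(i\partial_t+\partial_x^2)w=f$. Put $\rho=|w|^2$ and $p=\operatorname{Im}\langle w_x,w\rangle$. Then

$$\rho_t+2p_x=m,\qquad p_t+\partial_x\big(2|w_x|^2-\tfrac12\rho_{xx}\big)=q,\tag{2.7}$$

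where
$$m=2\operatorname{Im}\langle f,w\rangle,\qquad q=2\operatorname{Re}\langle f,w_x\rangle-\partial_x\operatorname{Re}\langle f,w\rangle.$$
Let $\Gamma_r(x)=w(x+r)\otimes\overline{w(x)}$, measured in the Hilbert tensor norm. If a tilde denotes translation by $r$, then

$$|\partial_x\Gamma_r|^2=|\tilde w_x|^2\rho+\tilde\rho|w_x|^2+\tfrac12\tilde\rho_x\rho_x-2\tilde pp.\tag{2.8}$$

Set $\mathcal I_r=\iint_{x>x'+r}[p(x)\rho(x')-\rho(x)p(x')]\,dx\,dx'$. By (2.7), (2.8) and integration by parts,

$$\frac{d\mathcal I_r}{dt}=2\|\partial_x\Gamma_r\|_2^2+\iint_{x>x'+r}\big[q(x)\rho(x')-\rho(x)q(x')+p(x)m(x')-m(x)p(x')\big].\tag{2.9}$$

If $m=0$ and $q=-\frac23G_x$, the last integral equals $\frac23\int(\tilde G\rho+\tilde\rho G)$. Finally, (2.8) with $r=0$ gives

$$\rho|w_x|^2-p^2\le\tfrac12|\partial_x\Gamma_0|^2,\qquad \|w\|_\infty^6\lesssim\|\rho\|_1\|\rho_x\|_2^2\lesssim\|w\|_2^2\|\partial_x\Gamma_0\|_2^2.\tag{2.10}$$

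## 3. Strichartz estimate and local theory

### 3.1. Strichartz estimate

**Lemma 3.1.** *Let $f$ have transverse spectrum in $\{\sqrt A\le2L\}$. Then $\|e^{it\Delta}f\|_{Z(\mathbb R)}\lesssim L\|f\|_2$. If in addition its $x$-frequencies lie in an interval of length $O(\ell)$, where $1\le\ell\le L$, then*
$$\|e^{it\Delta}f\|_{Z(\mathbb R)}\lesssim(\ell/L)^{1/10}L\|f\|_2 .$$

*Proof of Lemma 3.1.* The first bound follows from (2.2) and (2.4). For the second, a Galilean transformation lets us assume $|\xi|\lesssim\ell$. Let $f_j=\mathbf 1_{[j\ell,(j+1)\ell)}(\sqrt A)f$ and $u_j=e^{it\Delta}f_j$, for $0\le j\lesssim L/\ell$. By (2.1), Cauchy–Schwarz and (2.4),
$$\|u_j\|_{L^6_{t,x}L^8_y}\lesssim\ell^{1/2}L^{1/4}\|f_j\|_2 .$$

The time frequencies of $u_j$ lie in $-\ell^2[j^2,(j+1)^2+C]$, and the doubles of these intervals have bounded overlap. Choose smooth multipliers $T_j$ in time, adapted to the doubles, with $T_ju_j=u_j$. The map $(G_j)\mapsto\sum T_jG_j$ is bounded from $\ell^2L^2$ to $L^2$, and from $\ell^1L^{18}_{t,x}L^\infty_y$ to $L^{18}_{t,x}L^\infty_y$. Interpolating, as in [26], it is bounded from $\ell^{8/7}L^6_{t,x}L^8_y$ to $L^6_{t,x}L^8_y$. Hence
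$$\|e^{it\Delta}f\|_{L^6_{t,x}L^8_y}\lesssim(L/\ell)^{3/8}\ell^{1/2}L^{1/4}\|f\|_2=(\ell/L)^{1/8}L^{3/4}\|f\|_2 .$$
The second inequality of (2.2), Hölder's inequality and (2.4) finish the proof. □

**Proposition 3.2** (Strichartz estimate). *For every interval $I$,*

$$\|e^{it\Delta}f\|_{Z(I)}^6\lesssim\|f\|_{H^1}^2\sup_L\|e^{it\Delta}P_Lf\|_{Z(I)}^4\lesssim\|f\|_{H^1}^6.\tag{3.1}$$

*Proof of Proposition 3.2.* Let $a_L(t,x)=\|e^{it\Delta}P_Lf\|_{L^\infty_y}$ and $c_L=L\|P_Lf\|_2$. Then
$$\sum_L c_L^2\lesssim\|f\|_{H^1}^2,\qquad \|a_L\|_6\lesssim c_L,\qquad \|a_L\|_\infty\lesssim L^{1/2}c_L.$$
We claim that $\|a_La_K\|_3\lesssim(K/L)^{1/20}c_Lc_K$ for $K\le L$.

Put $\ell=\sqrt{KL}$ and split $P_Lf$ at $|\xi|=4\ell$. For the part with $|\xi|\le4\ell$, the claim follows from Lemma 3.1 and Hölder's inequality. For the other part, (2.2) and (2.5) bound the product in $L^2$ by $C\ell^{-1/2}c_Lc_K$. It is also bounded in $L^6$ by $CK^{1/2}c_Lc_K$. Interpolation gives the factor $(K/\ell)^{1/4}$ in $L^3$, which proves the claim.

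Now expand $(\sum a_L)^6$ and apply the claim to the highest and lowest frequencies. This gives
$$\|e^{it\Delta}f\|_{Z(I)}^6\lesssim\sup_L\|a_L\|^4_{L^6(I\times\mathbb R)}\sum_{K\le L}\Big(1+\log\frac LK\Big)^4\Big(\frac KL\Big)^{1/20}c_Lc_K ,$$
and Schur's test applies. □

### 3.2. Local theory

By (2.4), (3.1) and the Christ–Kiselev lemma,

$$\|u\|_{L^\infty_tH^1}+\|u\|_{S(I)}\lesssim\|u(t_0)\|_{H^1}+\|(i\partial_t+\Delta)u\|_{N(I)}.\tag{3.2}$$

The product rule and Hölder's inequality give

$$\|F(u)\|_N\lesssim\|u\|_Z^4\|u\|_S,\qquad\|F(u)-F(v)\|_N\lesssim(\|u\|_S+\|v\|_S)^4\|u-v\|_S.\tag{3.3}$$

**Proposition 3.3.** *Equation (1.1) is locally well-posed in $H^1$, and mass and energy are conserved. Moreover:*

**Part (i)** *$\|u\|_{S(I)}$ is bounded in terms of $\|u\|_{Z(I)}$ and $\|u(t_0)\|_{H^1}$, for any $t_0\in I$. If the $Z$ norm is finite up to an endpoint of the maximal lifespan, then that endpoint is infinite and $u$ scatters there.*

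**Part (ii)** *If $\mu=1$, then on the whole lifespan*

$$\iint|u(t,x)|_0^8\,dx\,dt\lesssim M(u)^{3/2}E(u)^{1/2}.\tag{3.4}$$

*Proof of Proposition 3.3.* By (3.2) and (3.3), the Duhamel map is a contraction on a small ball of $S(I)$ whenever the free evolution is small in $S(I)$. This holds for short $I$. For Part (i), subdivide into intervals of small $Z$ norm and use (3.2) and (3.3). Once $F(u)\in N(I)$, the function $e^{-it\Delta}u(t)$ has limits in $H^1$ at the endpoints of $I$.

On a compact interval, $u^L=P_{\le L}u$ solves (1.1) with the error $e^L=\mu(P_{\le L}F(u)-F(u^L))$. By (3.2), $u^L\to u$ in $S\cap L^\infty_tH^1$. By (3.3) and (2.6), $e^L\to0$ in $N\cap L^2_{t,x,y}$. The increments of the mass and energy of $u^L$ are bounded by a multiple of
$$\|e^L\|_N\|u^L\|_S+\|e^L\|_{L^2}\|u^L\|_{L^{10}}^5\longrightarrow0 .$$

For Part (ii), apply (2.9) to $u^L$ in $h^0$, with $r=0$ and $f=Au^L+F(u^L)+e^L$. The first term contributes nothing to $m$ or $q$. The second gives $m=0$ and $q=-\frac23G_x$, where $G=\int_\Sigma|u^L|^6\gtrsim\rho^3$. The contribution of the third tends to zero. Since $|\mathcal I_0|\lesssim M^{3/2}E^{1/2}$, we obtain (3.4). □

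## 4. The resonant system

In this section functions take values in $h^1$, and $|\cdot|=|\cdot|_1$. We fix $\sigma=19/20$ and $\theta=1/20$, so that $|g|_\sigma\le|g|_0^\theta|g|^{1-\theta}$.

### 4.1. The averaged nonlinearity

Write $g^\tau=e^{-i\tau A}g$, and let $\operatorname{Av}$ denote the mean value over $\tau\in\mathbb R$. Suppose $g$ has spectrum in $\{\sqrt A\le2L\}$, and fix $\varphi\neq0$ with $\hat\varphi\in C_c^\infty(\mathbb R)$. For $f=\lambda^{-1/2}\varphi(x/\lambda)g$,
$$\|e^{it\Delta}f\|_Z^6=\int\|e^{is\partial_x^2}\varphi\|_6^6\,\|g^{\lambda^2s}\|_\infty^6\,ds .$$
The function $\tau\mapsto\|g^\tau\|_\infty^6$ is almost periodic. Letting $\lambda\to\infty$ in Lemma 3.1 with $\ell=1$, we get $(\operatorname{Av}\|g^\tau\|^6_\infty)^{1/6}\lesssim L^{9/10}|g|_0$. A dyadic sum gives
$$(\operatorname{Av}\|g^\tau\|^6_\infty)^{1/6}\lesssim|g|_\sigma$$
for all finite sums of eigenfunctions. For such sums define
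$$\mathcal F(g_1,\dots,g_5)=\operatorname{Av}\,e^{i\tau A}\big(g_1^\tau\overline{g_2^\tau}g_3^\tau\overline{g_4^\tau}g_5^\tau\big),\qquad G(g)=\operatorname{Av}\int_\Sigma|g^\tau|^6,$$
and put $\mathcal F(g)=\mathcal F(g,\dots,g)$. By the product rule,

$$|\mathcal F(g_1,\dots,g_5)|\lesssim\sum_j|g_j|\prod_{i\ne j}|g_i|_\sigma.\tag{4.1}$$

Thus $\mathcal F$ and $G$ extend to $h^1$. They satisfy

$$\langle\mathcal F(g),g\rangle_0=G(g)\ge0,\qquad dG(g)g'=6\operatorname{Re}\langle\mathcal F(g),g'\rangle_0,\qquad\operatorname{Im}\langle\mathcal F(g),g\rangle_1=0.\tag{4.2}$$

The last identity follows from the first two by differentiating $G(g^\tau)=G(g)$. The resonant system is

$$(i\partial_t+\partial_x^2)v=\mathcal F(v).\tag{4.3}$$

**Theorem 4.1.** *For each $v_0\in L^2(\mathbb R;h^1)$, equation (4.3) has a unique global solution in $C_tL^2_x\cap L^4_tL^\infty_x$. Its $L^2$ norm is conserved, and $e^{-it\partial_x^2}v(t)$ converges in $L^2$ as $t\to\pm\infty$.*

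### 4.2. A Morawetz estimate in $h^1$

The energy and momentum of (4.3) involve the inner product of $h^0$, whereas the nonlinear estimates require $h^1$. The next lemma passes from one to the other.

**Lemma 4.2.** *Let $w\in C([0,T];L^2)$ solve $(i\partial_t+\partial_x^2)w=\mathcal F(w)+e$, where $w$ and $e$ have frequencies in $|\xi|\le10^4$. Suppose that*
$$\|w\|_{L^\infty L^2}\lesssim1,\qquad \|w_x(0)\|_2+\|e\|_{L^1L^2}\lesssim\varepsilon\le1.$$
*Put $\Lambda=\sup_r\|\partial_x\Gamma_r\|_{L^2_{t,x}}$. Then, uniformly in $T$,*
$$\|w_x\|_{L^\infty L^2}+\Lambda^2+\|w\|_{L^6L^\infty}^6\lesssim\varepsilon .$$

*Proof of Lemma 4.2.* Let $b=\|w_x\|_{L^\infty L^2}\lesssim1$, and let $\Lambda_0$ be the analogue of $\Lambda$ in $h^0$. Both $\Lambda$ and $\Lambda_0$ are finite. In either space, $e$ contributes $O(\varepsilon)$ to the time integral of (2.9).

We start in $h^0$. The energy $\int|w_x|_0^2+\frac13G(w)$ is initially $O(\varepsilon^2)$, because $\int G(w)\lesssim\|w_x\|_2^2$. Its derivative is $O(b\|e(t)\|_2)$, because $\|\mathcal F(w)\|_2\lesssim\|w_x\|_2^2\lesssim b$. Hence
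$$\|w_x\|_{L^\infty L^2h^0}\lesssim\varepsilon+\sqrt{\varepsilon b}.$$
By (4.2), the term $\mathcal F(w)$ gives $m=0$ and $q=-\frac23\partial_xG(w)$. So (2.9) yields

$$\Lambda_0^2\lesssim\varepsilon+\sqrt{\varepsilon b}.\tag{4.4}$$

We turn to $h^1$. Where $w\ne0$, write $w_x=i\omega w+\zeta$ with $\omega=p/\rho$. Then $|\omega||w|\le|w_x|$, and $|w||\zeta|\le|\partial_x\Gamma_0|$ by (2.10). Gauge invariance and (4.2) give
$$\partial_x\mathcal F(w)=i\omega\mathcal F(w)+\mathcal F'(w)\zeta,\qquad\operatorname{Re}\langle\mathcal F(w),w_x\rangle_1=\operatorname{Re}\langle\mathcal F(w),\zeta\rangle_1 .$$
Therefore, by (4.1),

$$|\operatorname{Re}\langle\mathcal F(w),w_x\rangle_1|\lesssim|w|_\sigma^4|\partial_x\Gamma_0|,\qquad|\operatorname{Im}\langle\partial_x\mathcal F(w),w_x\rangle_1|\lesssim|w|_\sigma^3|\partial_x\Gamma_0||w_x|.\tag{4.5}$$

By (2.10) and interpolation,
$$\|w\|^3_{L^6L^\infty}\lesssim\Lambda,\qquad \|w\|^3_{L^6L^\infty h^\sigma}\lesssim\Lambda_0^\theta\Lambda^{1-\theta}.$$
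Differentiating $\|w_x\|_2^2$ and using the second bound in (4.5), we find $b\lesssim\varepsilon+\Lambda_0^\theta\Lambda^{2-\theta}$.

In (2.9), the term $\mathcal F(w)$ again gives $m=0$. The first part of $q$ is estimated by (4.5). The part $\partial_x\langle\mathcal F(w),w\rangle_1$ integrates to terms bounded by $\int|w|_\sigma^4|w|^2|w(\cdot\pm r)|^2$. After integration in time, each of these contributes $O(\Lambda_0^\theta\Lambda^{2-\theta})$. Since $|\mathcal I_r|\lesssim b$, we arrive at
$$b+\Lambda^2\lesssim\varepsilon+\Lambda_0^\theta\Lambda^{2-\theta}.$$
Young's inequality and (4.4) give $b+\Lambda^2\lesssim\varepsilon+\sqrt{\varepsilon b}$, and the lemma follows. □

Suppose $w^1,w^2$ are convolutions of $w$ with finite measures $\nu_1,\nu_2$, and their frequency supports are at distance $d$. Then $w^1\otimes\overline{w^2}$ is an average of translates of the $\Gamma_r$ and has frequencies $|\xi|\ge d$. Thus

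$$\big\||w^1||w^2|\big\|_{L^2_{t,x}}\lesssim d^{-1}\varepsilon^{1/2}\|\nu_1\|\|\nu_2\|.\tag{4.6}$$

### 4.3. Global existence and scattering

*Proof of Theorem 4.1.* We have $\|\mathcal F(v)\|_{L^1L^2}\lesssim\|v\|_{L^4L^\infty}^4\|v\|_{L^\infty L^2}$, and a similar bound for differences. Together with (2.4) and (4.2), this gives local well-posedness and conservation of the $L^2$ norm. It also shows that a finite $L^4L^\infty$ norm implies continuation or scattering.

We first prove global existence. By conjugation it suffices to consider $t\ge0$. Constants may depend on $\|v_0\|_2$.

Write $v_{\le a}=\chi(i\partial_x/a)v$ and $v_{>a}=v-v_{\le a}$, and set $w=v_{\le1000}$. Let $\varepsilon>0$ be small. After the scaling $v\mapsto\lambda^{-1/2}v(t/\lambda^2,x/\lambda)$ with $\lambda$ large, we have
$$\|w_x(0)\|_2+\|v_{>1000}(0)\|_2\le\varepsilon.$$
On a compact interval $[0,T]$ of existence, define
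$$\mathcal R(T)=\|\mathcal F(v)-\mathcal F(v_{\le100})\|_{L^1L^2}+\|\mathcal F(w)-\mathcal F(v_{\le100})\|_{L^1L^2}.$$
We will show that

$$\mathcal R(T)\le\varepsilon\quad\Longrightarrow\quad\mathcal R(T)\lesssim\varepsilon^{3/2}.\tag{4.7}$$

Let $\|z\|_{\mathcal Y}=\|z\|_{L^\infty L^2}+\|(i\partial_t+\partial_x^2)z\|_{L^1L^2}$. This norm controls $L^4L^\infty$, and bounded Fourier multipliers act boundedly on it.

Assume $\mathcal R(T)\le\varepsilon$. Since $\mathcal F(v_{\le100})$ has frequencies $|\xi|\le1000$, we have $\|v_{>1000}\|_{\mathcal Y}\lesssim\varepsilon$. For the same reason, Lemma 4.2 applies to $w$ with $e=\mathcal F(v)_{\le1000}-\mathcal F(w)$.

**Step 1: frequencies away from zero.** We claim that

$$\|\mathbf 1_{|\xi|\ge1/4}\,v\|_{\mathcal Y}+\|\mathbf 1_{|\xi|\ge1/4}\,\mathcal F(w)\|_{L^1L^2}\lesssim\varepsilon,\tag{4.8}$$

where the indicators denote Fourier multipliers. For $j\ge0$ let $\gamma_j=(1+2^{-j})/8$. Let $Q_j$ be a multiplier with values in $[0,1]$, smooth at scale $2^{-j}$, equal to $0$ for $|\xi|\le\gamma_{j+1}$ and to $1$ for $|\xi|\ge\gamma_j$. Lemma 4.2 gives $\|Q_jw\|_{L^\infty L^2}\lesssim\varepsilon$, uniformly in $j$. Put $n_j=\|Q_jw\|^4_{L^4L^\infty}$.

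The difference $\mathcal F(w)-\mathcal F(Q_{j+2}w)$ is a sum of five terms, each with a factor $(1-Q_{j+2})w$. Let $d=\gamma_{j+1}-\gamma_{j+2}$. Split that factor smoothly into $O(1/d)$ pieces, each with frequencies within $d/100$ of a point $\xi_0$ satisfying $|\xi_0|\le\gamma_{j+2}$. Split every other factor into a near part, with $|\xi-\xi_0|\le d/10$, and a far part, with $|\xi-\xi_0|\ge d/20$.

If all factors are near, the output frequency is within $d/2$ of $\xi_0$, so $Q_j$ annihilates the term. Otherwise we apply (4.6) to a separated pair and put the other three factors in $L^6L^\infty$. All the multipliers involved are convolutions with measures of mass $O(2^{Cj})$. Also $\|\mathcal F(Q_{j+2}w)\|_{L^1L^2}\lesssim\varepsilon n_{j+2}$. Hence

$$\|Q_j\mathcal F(w)\|_{L^1L^2}\lesssim\varepsilon\,(n_{j+2}+2^{Cj}).\tag{4.9}$$

Divide $[0,T]$ into $O(n_{j+2}+2^{Cj})$ intervals on which the forcing term of $Q_jw$ has $L^1L^2$ norm at most $\varepsilon$. Applying (2.4) on each of them gives
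$$n_j\le C'\varepsilon^4(n_{j+2}+2^{Cj}),$$
with $C,C'$ independent of $j$ and $T$. We also have the trivial bound $n_j\lesssim T$, by Bernstein's inequality. For small $\varepsilon$, iteration therefore yields $n_0+n_2\lesssim\varepsilon^4$. Now (4.9) with $j=0$ proves (4.8).

**Step 2: an improved bilinear estimate.** Let $l=v_{\le1}=w_{\le1}$. We have
$$|\mathcal F(w)-\mathcal F(l)|\lesssim|w_{>1}|\big(|w_{\le1/4}|^4+|w_{>1/4}|^4+|w_{>1}|^4\big).$$
By (4.6), (4.8) and Lemma 4.2, this is $O(\varepsilon)$ in $L^1L^2$. Using (4.8) again, we get $(i\partial_t+\partial_x^2)l=\mathcal F(l)+e_l$ with $\|e_l\|_{L^1L^2}\lesssim\varepsilon$.

Let $z$ be either $v-v_{\le100}$ or $w-v_{\le100}$. Let $z^+$ be its projection to $100\le\xi\le K$, so that $\|z^+\|_{\mathcal Y}\lesssim\varepsilon$. By the first law in (2.7) and by (4.2),
$$\frac d{dt}\iint_{x>x'}|z^+(x)|^2|l(x')|^2=2\int(p_{z^+}\rho_l-\rho_{z^+}p_l)\,dx+O_{L^1_t}(\varepsilon^2).$$
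The integral on the right equals $\operatorname{Im}\int\langle\partial_x(z^+\otimes\bar l),z^+\otimes\bar l\rangle$. It is at least $\|z^+\otimes\bar l\|_2^2$, since this tensor has frequencies $\xi\ge98$. The double integral is $O(\varepsilon^2)$. We integrate in time, let $K\to\infty$, and treat negative frequencies in the same way. This gives
$$\big\||z||l|\big\|_{L^2_{t,x}}\lesssim\varepsilon .$$

**Step 3: closing the bootstrap.** Both terms of $\mathcal R(T)$ are bounded by a multiple of
$$\big\||z|\big(|l|^4+|v_{\le100}-l|^4+|z|^4\big)\big\|_{L^1L^2}\lesssim\varepsilon\|l\|^3_{L^6L^\infty}+\varepsilon^5\lesssim\varepsilon^{3/2}.$$
This proves (4.7). By continuity, $\mathcal R(T)\le\varepsilon$ throughout the lifespan. Thus $v_{>1000}$ is bounded in $L^4L^\infty$, while $w$ is bounded in $L^\infty_{t,x}$. So $v$ is global.

**Step 4: scattering.** We use the pseudoconformal symmetry, in the manner of [1]. Since $\mathcal F(cg)=|c|^4c\,\mathcal F(g)$ for $c\in\mathbb C$, the function
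$$\tilde v(t,x)=t^{-1/2}e^{ix^2/4t}v(-1/t,x/t)$$
solves (4.3) for $t>0$. By what we have proved, it extends to a global solution. Hence
$$\|v\|_{L^4((-\infty,-1];L^\infty)}=\|\tilde v\|_{L^4((0,1];L^\infty)}<\infty.$$
Conjugation gives the same conclusion at $+\infty$. □

## 5. Profile approximation

### 5.1. Frames

**Definition 5.1.** A *frame* is a sequence $(\lambda_n,\xi_n,t_n,x_n)$ of one of the following kinds.

**(a)** A *Euclidean frame* has $\lambda_n\to0$ and $\xi_n=0$, and it also includes points $y_n\in\Sigma$. We require that either $d(y_n,\partial\Sigma)/\lambda_n\to\infty$ or $y_n\in\partial\Sigma$. Accordingly, let $\kappa_n$ be normal or boundary normal coordinates at $y_n$, and let $\Omega$ be $\mathbb R^3$ or a half-space. Put
$$T_nu(s,X,Y)=\lambda_n^{1/2}u\big(t_n+\lambda_n^2s,\ x_n+\lambda_nX,\ \kappa_n(\lambda_nY)\big).$$
The limit space $\mathcal X$ is $\dot H^1(\Omega)$, with zero trace in the Dirichlet case. The limit spacetime norm is $\mathcal Z=L^{10}_{s,X,Y}$.

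**(b)** A *scale-one frame* has $\lambda_n=1$ and $\xi_n=0$. A *large-scale frame* has $\lambda_n\to\infty$. In both cases put
$$T_nu(s,X)=\lambda_n^{1/2}e^{-i\xi_nx+i\xi_n^2(t-t_n)}e^{itA}u(t,x),$$
where $t=t_n+\lambda_n^2s$ and $x=x_n+2\xi_n(t-t_n)+\lambda_nX$. Here $\mathcal X=L^2(\mathbb R;h^1)$ and $\mathcal Z=L^6_{s,X}h^1$.

Two frames are *equivalent* if
$$\Big|\log\frac{\lambda_n}{\lambda_n'}\Big|+\lambda_n|\xi_n-\xi_n'|+\frac{|t_n-t_n'|}{\lambda_n^2}+\frac{|x_n-x_n'-2\xi_n'(t_n-t_n')|}{\lambda_n}+\frac{d(y_n,y_n')}{\lambda_n}$$
is bounded, and *orthogonal* if it tends to infinity. The last term is included only when both frames are Euclidean.

We write $\mathcal U(s)$ for the free group on $\mathcal X$. It is $e^{is\Delta_\Omega}$ in case (a) and $e^{is\partial_X^2}$ in case (b). Functions on a half-space are identified with their odd (Dirichlet) or even (Neumann) extensions.

We pass to subsequences freely. The *limit interval* of $I_n$ is the limit of $\lambda_n^{-2}(I_n-t_n)$. We call $U$ the *profile* of $u_n$ if $T_nu_n(s_n)\rightharpoonup U(s)$ whenever $s_n\to s$. In case (a) this convergence is local in space. Profiles in equivalent frames differ by a symmetry of the limit free equation, which preserves the $\mathcal Z$ norms on corresponding intervals.

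### 5.2. The limit equations

**Lemma 5.2.** *Let $u_n$ solve (1.1) on $J_n\ni t_n$, with uniformly bounded $L^\infty_tH^1$ and $S(J_n)$ norms. Suppose the limit interval $J$ has positive length. Then a subsequence has a weakly continuous profile $U$ on $J$, bounded in $\mathcal X$.*

**Part (i)** *In a Euclidean frame, $U\in C(J;\dot H^1)\cap L^{10}$ solves $(i\partial_s+\Delta)U=\mu F(U)$ on $\mathbb R^3$.*

**Part (ii)** *In a large-scale frame, with $\mu=1$, $U\in C(J;L^2)\cap L^4L^\infty$ solves (4.3).*

*Likewise, in any frame, free waves with data bounded in $H^1$ have a profile of the form $\varphi(s)=\mathcal U(s)\varphi(0)$.*

*Proof of Lemma 5.2.* In every frame $T_nu_n$ is bounded, and its equation makes it equicontinuous in time with values in distributions. So the profile exists by Arzelà–Ascoli.

In a Euclidean frame, the rescaled metrics converge smoothly on compact sets to the flat metric. By Rellich's theorem, $T_nu_n\to U$ locally in $C_sL^5$. We can therefore pass to the limit in the weak formulation. In the Dirichlet case the zero trace is preserved, and in the Neumann case test functions may be nonzero on the boundary. So the reflected limit solves the equation on $\mathbb R^3$.

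The $L^{10}$ norm, the $Z$ norm and the $L^6_{t,x}L^2_y$ norm of the gradient are scale invariant, so their bounds pass to $U$. Thus $\nabla F(U)\in L^{6/5}_{s,X}L^2_Y$. Duhamel's formula and (2.4) give $U\in C_s\dot H^1$.

In a large-scale frame, $v_n=T_nu_n$ solves
$$(i\partial_s+\partial_X^2)v_n=F_{t_n+\lambda_n^2s}(v_n),\qquad F_\tau(g):=e^{i\tau A}F(e^{-i\tau A}g).$$
Here $v_n$ is bounded in $L^6_{s,X}h^1$, and the right side is bounded in $L^{6/5}_{s,X}h^1$. Local smoothing, the compactness of $h^1\subset h^\sigma$ and the Aubin–Lions lemma give $v_n\to U$ in $L^2_{\rm loc}h^\sigma$, hence in $L^5_{\rm loc}h^\sigma$.

Let $\mathsf e$ be an eigenfunction of $A$. Since $h^\sigma\subset L^5(\Sigma)$,
$$|\langle F_\tau(g)-F_\tau(g'),\mathsf e\rangle_0|\lesssim_{\mathsf e}(|g|_\sigma+|g'|_\sigma)^4|g-g'|_\sigma$$
uniformly in $\tau$, and the same bound holds for $\mathcal F$. To find the limit of the nonlinear term, we may therefore replace $v_n$ by $U$, and then $U$ by its projection to finitely many eigenfunctions. For such $U$, the function $\langle F_\tau(U),\mathsf e\rangle_0$ is a trigonometric polynomial in $\tau$ with locally integrable coefficients. By the Riemann–Lebesgue lemma, only its mean survives. Thus $U$ solves (4.3) in distributions. Since $\mathcal F(U)\in L^{6/5}_{s,X}h^1$, estimate (2.4) gives the stated regularity.

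The statement on free waves follows by omitting the nonlinearity. □

### 5.3. Extinction and orthogonality

We extend $e^{it\Delta}$ componentwise to $L^2(\mathbb R;\mathfrak k)$. To each test function $\psi$ we attach vectors $\Theta_n$ in this space.

In a Euclidean frame, take $\psi\in C_c^\infty(\overline\Omega)$, supported away from the boundary in the Dirichlet case. Put
$$\psi_n(x,\kappa_n(y))=\lambda_n^{-1/2}\psi\Big(\frac{x-x_n}{\lambda_n},\frac y{\lambda_n}\Big),\qquad\Theta_n=e^{-it_n\Delta}D\psi_n .$$
In the other frames, take $\psi\in C_c^\infty(\mathbb R;h^1)$ and put
$$\psi_n=\lambda_n^{-1/2}e^{i\xi_nx}e^{-it_nA}\psi\Big(\frac{x-x_n}{\lambda_n}\Big),\qquad\Theta_n=e^{-it_n\Delta}(\psi_n,0).$$
These test functions are dense in $\mathcal X$. If $e^{it\Delta}f_n$ has profile $\varphi$, a change of variables gives

$$\|\Theta_n\|\to\|\psi\|_{\mathcal X},\qquad\langle Df_n,\Theta_n\rangle\to\langle\varphi(0),\psi\rangle_{\mathcal X}.\tag{5.1}$$

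**Lemma 5.3** (Extinction lemma). *For $T\ge1$,*
$$\|e^{it\Delta}\Theta_n\|_{L^6_{t,x}(|t-t_n|\ge T\lambda_n^2;\,\mathfrak k)}\lesssim_\psi T^{-1/6}.$$
*If $\Theta_n$ and $\Theta_n'$ belong to orthogonal frames, then $\langle\Theta_n,\Theta_n'\rangle\to0$.*

*Proof of Lemma 5.3.* In every case
$$e^{it_n\Delta}\Theta_n=\lambda_n^{-1/2}e^{i\xi_nx}\Psi_n\big((x-x_n)/\lambda_n\big),$$
where the $\mathfrak k$-valued functions $\Psi_n$ have a common compact support and uniformly bounded derivatives of each order. The transverse flow is unitary on $\mathfrak k$. So one-dimensional dispersion gives, in the coordinates $(s,X)$ of the frame,

$$|e^{it\Delta}\Theta_n|_{\mathfrak k}\lesssim_\psi\lambda_n^{-1/2}\langle s\rangle^{-1/2}\big\langle X/\langle s\rangle\big\rangle^{-2}.\tag{5.2}$$

This proves the first assertion.

The Fourier transform of $\Theta_n$ in $x$ is $O(\lambda_n^{1/2}\langle\lambda_n(\xi-\xi_n)\rangle^{-2})$. Hence Plancherel's theorem gives orthogonality when the scales or the frequencies separate. If they do not, but the times or the $x$-positions separate, use (5.2) for $\Theta_n'$ at time $t_n$.

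In the remaining case, both frames are Euclidean and only $y_n,y_n'$ separate. The profile of $e^{i(t-t_n')\Delta}\psi_n'$ in the first frame then vanishes at the finite time $\lim(t_n'-t_n)/\lambda_n^2$. It is therefore zero, and (5.1) applies. □

**Lemma 5.4.** *In the setting of Lemma 5.2, let $a_n\in J_n$ satisfy $(a_n-t_n)/\lambda_n^2\to\alpha\in[-\infty,\infty)$. Let $\varphi$ be the profile of $e^{i(t-a_n)\Delta}u_n(a_n)$. If $\alpha$ is finite, then $\varphi(\alpha)=U(\alpha)$. If $\alpha=-\infty$, then $\mathcal U(-s)U(s)\rightharpoonup\varphi(0)$ as $s\to-\infty$.*

*Proof of Lemma 5.4.* For finite $\alpha$, both sides are the weak limit of the same sequence. For $\alpha=-\infty$, fix $s<-1$ and let $b_n=t_n+\lambda_n^2s$. By Duhamel's formula and Lemma 5.3,
$$\big|\big\langle D\big(e^{-ib_n\Delta}u_n(b_n)-e^{-ia_n\Delta}u_n(a_n)\big),\Theta_n\big\rangle\big|\lesssim_\psi|s|^{-1/6}\|F(u_n)\|_{N(J_n)}.$$
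By (5.1) and the finite case, the left side tends to $|\langle\mathcal U(-s)U(s)-\varphi(0),\psi\rangle_{\mathcal X}|$. Now let $s\to-\infty$. □

### 5.4. Finding a frame

**Proposition 5.5.** *Suppose $\|f_n\|_{H^1}\le B$ and $\|e^{it\Delta}f_n\|_{Z(I_n)}\ge\eta>0$. Along a subsequence there is a frame, with $t_n\in I_n$, in which the profile $\varphi$ of $e^{it\Delta}f_n$ satisfies $\|\varphi\|_{\mathcal Z(I)}>0$ on the limit interval $I$. Unless the frame is scale-one,*
$$\|\varphi\|_{\mathcal Z(I)}\ge c(B,\eta)>0 .$$

*Proof of Proposition 5.5.* Constants may depend on $B$ and $\eta$. By (3.1), there is $L=L_n$ such that $u_L=e^{it\Delta}P_Lf_n$ satisfies $\|u_L\|_{Z(I_n)}\gtrsim1$. Let $\delta>0$ be a small constant, fixed in Case 2.

**Case 1:** $L_n\le\delta^{-1}$. Only boundedly many eigenfunctions occur in $u_L$. So for one of them, say $\mathsf e$, the scalar function $g_n=\langle f_n,\mathsf e\rangle_0$ satisfies $\|e^{it\partial_x^2}g_n\|_{L^6(I_n\times\mathbb R)}\gtrsim1$.

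We apply the $L^2(\mathbb R)$ profile decomposition [4, 18]. It writes $e^{it\partial_x^2}g_n$ as a sum of free waves $\varphi^j$, moved by scalings, boosts and spacetime translations, plus a remainder that can be made arbitrarily small in $L^6$. Each $\varphi^j$ is the weak limit along its own parameters. Also $\sum\|\varphi^j(0)\|_2^2\le B^2$, and products of distinct terms tend to zero in $L^3$. If $I^j$ are the corresponding limit intervals, then
$$1\lesssim\sum_j\|\varphi^j\|^6_{L^6(I^j\times\mathbb R)}\lesssim\sup_j\|\varphi^j\|^4_{L^6(I^j\times\mathbb R)}.$$

Choose $j$ nearly attaining the supremum, and shift its time parameter by $O(\lambda_n^2)$ so that $t_n\in I_n$. Since $g_n$ is bounded in $H^1(\mathbb R)$ and the weak limit is nonzero, $\lambda_n^{-1}$ and $\xi_n$ are bounded. So the parameters either form a large-scale frame or are equivalent to a scale-one frame. The $\mathsf e$-component of $\varphi$ is $\varphi^j$, up to a symmetry, which proves the result.

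**Case 2:** $L_n>\delta^{-1}$. We use the broad–narrow decomposition of [2]. Split the $x$-frequencies of $u_L$ smoothly into $O(1/\delta)$ intervals $\nu$ of length $\simeq\delta L$. Let $a_\nu(t,x)$ be the $L^\infty_y$ norms of the pieces. Comparing each piece with the largest one gives
$$\|u_L\|_{L^\infty_y}\lesssim\max_\nu a_\nu+\delta^{-1}\max_{\operatorname{dist}(\nu,\nu')\ge\delta L}(a_\nu a_{\nu'})^{1/2}.$$
By Lemma 3.1, the first term has $L^6$ norm at most $(\sum\|a_\nu\|_6^6)^{1/6}\lesssim\delta^{1/10}$. Fix $\delta$ so small that this term can be absorbed. For separated pairs, (2.2) and (2.5) give $\|a_\nu a_{\nu'}\|_2\lesssim L^{-1/2}$. Interpolating with $L^\infty$, we obtain
$$1\lesssim L^{-1/3}\|u_L\|^{2/3}_{L^\infty(I_n\times\mathbb R\times\Sigma)}.$$

So there are $t_n\in I_n$ and $z_n=(x_n,y_n)$ with $|u_L(t_n,z_n)|\gtrsim L^{1/2}$. By (2.3), the kernel $P_L(z_n,\cdot)$ has $L^{6/5}$ norm $O(R^{-10}L^{1/2})$ outside $B(z_n,R/L)$. Using $H^1\subset L^6$ there and Cauchy–Schwarz inside, we find a fixed $R$ such that

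$$\|e^{it_n\Delta}f_n\|_{L^2(B(z_n,R/L))}\gtrsim L^{-1}.\tag{5.3}$$

Also $|I_n|\gtrsim L^{-2}$, because Bernstein's inequality gives $\|u_L\|_{Z(I_n)}\lesssim|I_n|^{1/6}L^{1/3}$.

If $L_n$ is bounded, take the scale-one frame at $(t_n,x_n)$. By (5.3) and Rellich's theorem its profile is nonzero, and $I$ has positive length.

If $L_n\to\infty$, take the Euclidean frame with $\lambda_n=L_n^{-1}$. We move $y_n$ to the nearest boundary point if $L_nd(y_n,\partial\Sigma)$ is bounded. Then (5.3) gives $\|\varphi(0)\|_{L^2(\mathcal B)}\gtrsim1$ on a ball $\mathcal B$ of radius $2R$. Since $\|\varphi(s)-\varphi(0)\|_2\lesssim|s|^{1/2}$, this bound persists on a subinterval of $I$ of length $\gtrsim1$. Hölder's inequality gives $\|\varphi\|_{\mathcal Z(I)}\gtrsim1$. □

## 6. Rigidity theorem

### 6.1. The defocusing case

**Theorem 6.1.** *Let $\mu=1$ and $E_0>0$. Then $\|u\|_{Z(I)}$ is bounded uniformly over all solutions on compact intervals $I$ with $M(u)+E(u)\le E_0$.*

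By Proposition 3.3 and (2.6), this implies Theorem 1.2.

*Proof of Theorem 6.1.* All these solutions satisfy $\|u(t)\|_{H^1}\le B:=\sqrt{2E_0}$. Fix a small $\eta=\eta(B)$, and suppose the theorem fails. Then there are solutions $u_n$ whose lifespans contain $n^2$ consecutive intervals of $Z$ norm $\eta$. By (3.4), we can select $n$ consecutive ones, $I_n^k=[a_n^k,a_n^{k+1}]$ for $1\le k\le n$, such that

$$\int_{a_n^1}^{a_n^{n+1}}\!\!\int|u_n|_0^8\,dx\,dt\lesssim\frac1n.\tag{6.1}$$

Let $f_n^k=e^{-ia_n^k\Delta}u_n(a_n^k)$. By (3.2) and (3.3),
$$\|e^{it\Delta}f_n^k\|_{Z(I_n^k)}\ge\eta-CB\eta^4\ge\eta/2 .$$
Proposition 5.5 and a diagonal argument provide a frame $\mathcal O^k$ for every $k\ge1$. We may assume that any two of these frames are equivalent or orthogonal, and that all the limits below exist. Let $c=c(B,\eta/2)$.

Fix $k$ and work in the frame $\mathcal O^k$. Let $\varphi^j$ be the profile of $e^{it\Delta}f_n^j$, and put
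$$\alpha^j=\lim_n\frac{a_n^j-t_n}{\lambda_n^2}\in[-\infty,\infty].$$
The sequence $\alpha^j$ is nondecreasing, with $\alpha^k\le0\le\alpha^{k+1}$ and $\alpha^k<\alpha^{k+1}$. For each fixed $m>k$, the norms $\|u_n\|_{S([a_n^1,a_n^m])}$ are bounded by Proposition 3.3. So Lemma 5.2 gives a profile $U$ of $u_n$ on $\mathbb R\cap\bigcup_m[\alpha^1,\alpha^m]$.

**Step 1: no frame is scale-one.** In a scale-one frame, (6.1) forces $U=0$. Lemma 5.4 then gives $\varphi^k=0$, contrary to Proposition 5.5.

Thus the frame is Euclidean or large-scale. By Lemma 5.2, uniqueness, and Theorem 2.1 or Theorem 4.1, $U$ extends to a global solution of its limit equation, and

$$\mathcal U(-s)U(s)\ \text{converges in }\mathcal X\text{ as }s\to\pm\infty.\tag{6.2}$$

**Step 2: each equivalence class is finite.** Suppose that $\mathcal O^j$ is equivalent to $\mathcal O^k$ for infinitely many $j$. For all these $j$,

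$$\|\varphi^j\|_{\mathcal Z((\alpha^j,\alpha^{j+1}))}\ge c.\tag{6.3}$$

These intervals are nonempty and disjoint. In particular, $\alpha^j$ is finite for all such $j>k$. By Lemma 5.4, $\varphi^j(0)=\mathcal U(-\alpha^j)U(\alpha^j)$, and by (6.2) these vectors lie in a compact subset of $\mathcal X$. By the Strichartz inequality, the $\varphi^j$ lie in a compact subset of $\mathcal Z(\mathbb R)$. Their norms on disjoint intervals must then tend to zero, which contradicts (6.3).

**Step 3: every frame is visible in $f_n^1$.** We claim that

$$\|\varphi^1(0)\|_{\mathcal X}\ge c',\tag{6.4}$$

where $c'>0$ is independent of $k$. The Strichartz inequality gives $\|\varphi^k(0)\|_{\mathcal X}\gtrsim c$.

If $\alpha^k=-\infty$, then $\alpha^1=-\infty$, and Lemma 5.4 gives $\varphi^1=\varphi^k$.

If $\alpha^k$ is finite, then $c\lesssim\|U(\alpha^k)\|_{\mathcal X}\le B$. Conservation of the Euclidean energy, or of the $L^2h^1$ norm, gives $\|U(s)\|_{\mathcal X}\ge c'$ for all $s$. By Lemma 5.4 and (6.2), $\varphi^1(0)$ is either $\mathcal U(-\alpha^1)U(\alpha^1)$ or the strong limit of $\mathcal U(-s)U(s)$ at $-\infty$. This proves (6.4).

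**Step 4: conclusion.** By Step 2, there are $K$ pairwise orthogonal frames among the $\mathcal O^k$, for any $K$. By (6.4) and (5.1), each of them has a test sequence with
$$\|\Theta_n\|\to1,\qquad \lim_n|\langle Df_n^1,\Theta_n\rangle|\ge c'/2.$$
These sequences are asymptotically orthonormal by Lemma 5.3. Bessel's inequality gives $K(c')^2/4\le B^2$, which is false for large $K$. □

### 6.2. Energy trapping and the focusing case

*Proof of Theorem 1.3.* We use the energy trapping argument of [17], with the mass correction of [30]. By (1.3),
$$E_*(f)\ge g(\|f\|_*^2),\qquad g(y)=\frac y2-\frac{C_3^6}6y^3 .$$
On $[0,\|\nabla W\|_2^2]$, the function $g$ increases from $0$ to $E_{\mathbb R^3}(W)$. Since $E_*$ is conserved, continuity gives

$$\sup_t\|u(t)\|_*<\|\nabla W\|_2 .\tag{6.5}$$

Suppose $u$ blows up in finite time, say in the future. By Proposition 3.3, there are consecutive intervals $[b^j,b^{j+1}]$ of $Z$ norm $\eta$ accumulating at the blow-up time. We repeat the proof of Theorem 6.1 with $u_n=u$ and $a_n^k=b^{n+k}$. Now $|I_n^k|\to0$, while the limit intervals have positive length. So all the frames $\mathcal O^k$ are Euclidean, and (6.1) is not needed.

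It remains to check that each profile $U$ satisfies the hypotheses of Theorem 2.1. By (6.5) and weak lower semicontinuity, $\|\nabla U(0)\|_2<\|\nabla W\|_2$. Choose $\psi\in C_c^\infty(\mathbb R^3)$ close to $U(0)$ in $\dot H^1$, and let $r_n=u(t_n)-\psi_n$. Weak convergence of the gradients and strong local $L^5$ convergence give
$$\|u(t_n)\|_*^2-\|r_n\|_*^2\to\|\nabla U(0)\|_2^2-\|\nabla(U(0)-\psi)\|_2^2,$$
$$E_*(u_0)-E_*(r_n)\to E_{\mathbb R^3}(U(0))-E_{\mathbb R^3}(U(0)-\psi).$$
By the first limit and (6.5), $\|r_n\|_*\le\|\nabla W\|_2$ for large $n$, and hence $E_*(r_n)\ge0$. Letting $\psi\to U(0)$ in the second limit, we obtain
$$E_{\mathbb R^3}(U(0))\le E_*(u_0)<E_{\mathbb R^3}(W).$$

So Theorem 2.1 gives (6.2). The same trapping argument on $\mathbb R^3$ shows that $E_{\mathbb R^3}(U)\simeq\|\nabla U(s)\|_2^2$ for all $s$. Steps 2–4 above now apply without change and give a contradiction. □
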